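\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Flattening a smooth CR singular point\\ of real codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}: Let $M\subset\C^{n+1}$, $n\ge2$, be a $C^\infty$ submanifold of real codimension two whose CR points are non-minimal. We prove that $M$ bounds a Levi-flat hypersurface, smooth up to the boundary, near every point at which some hypersurface containing $M$ has two positive Levi eigenvalues. The point may be elliptic, parabolic, hyperbolic or degenerate, and it need not be an isolated CR singularity. Thus the real analytic flattening theorem of Fang and Huang has a smooth counterpart at all non-degenerate points except the indefinite ones in $\C^3$, where we give a counterexample. As an application, we solve the Levi-flat Plateau problem for graphs over strongly pseudoconvex boundaries, with smoothness up to the boundary and with no hypothesis on the complex points.

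\tableofcontents

\section{Introduction}

A point $p$ of a real submanifold $M\subset\C^{n+1}$ is a CR point if the spaces $T^c_qM=T_qM\cap iT_qM$ have constant dimension for $q$ near $p$. Otherwise it is a CR singular point. In 1965 Bishop [Bis] found that a surface in $\C^2$ bounds a family of holomorphic discs near an elliptic CR singular point, and he asked for the structure of their union. By the work of Kenig--Webster [KW1-2], Moser--Webster [MW], Huang--Krantz [HK] and Huang [Hu], the union is the local hull of holomorphy. It is a Levi-flat hypersurface, which is smooth or real analytic up to the boundary when the surface is. The corresponding global problem was studied by Bedford--Gaveau [BG], Bedford--Klingenberg [BK], Shcherbina [Sh] and Chirka--Shcherbina [CS].

Dolbeault, Tomassini and Zaitsev [DTZ1-2] posed Bishop's problem for submanifolds $M\subset\C^{n+1}$ of real codimension two with $n\ge2$. The problem is now overdetermined, because the leaves of a Levi-flat hypersurface bounded by $M$ cut out hypersurfaces of $M$ that contain $T^cM$. The question is whether this is the only obstruction near a CR singular point, and how regular the solution is there.

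We use coordinates $(z,w)\in\C^n\times\C$, with $w=u+iv$. Smooth always means $C^\infty$. Near a CR singular point, coordinates can be chosen in which the point is $0$ and $M$ is given by
\begin{equation}\label{graph}
w=F(z)=2\Re(z\mathcal Az^t)+z\mathcal B\bar z^t+O(|z|^3).
\end{equation}

\begin{definition}
(A) $M$ is \emph{non-minimal} at a CR point $q$ if there is a submanifold $N\subset M$ through $q$, of smaller dimension, with $T^cM\subset TN$ along $N$.
(B) $M$ can be \emph{smoothly flattened} at $p$ if, near $p$, it is the boundary of a Levi-flat hypersurface that is a smooth manifold with boundary.
(C) The singular point in \eqref{graph} is \emph{non-degenerate} if $\det\mathcal B\ne0$. It is \emph{definite} if a multiple of $\mathcal B$ is a positive definite Hermitian matrix. It is \emph{elliptic} if the whole quadratic part of $F$ can be made real and positive definite.
\end{definition}

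Suppose that $M$ is non-minimal at its CR points. Fang and Huang [FH, Theorem 1.2] proved that at a non-degenerate singular point of a smooth $M$, the matrix $\mathcal B$ is a multiple of a Hermitian one. For real analytic $M$ they went on to prove, extending Huang--Yin [HY1-2], that $M$ is locally biholomorphic to a submanifold of $\C^n\times\R$. Only one family of indefinite quadratic parts in $\C^3$ was excluded. These proofs establish Levi-flatness near one point, or to infinite order, and then use analytic continuation.

For smooth $M$, the elliptic case was considered in [DTZ1] and by Burcea [Bur], and it was settled by Fang, Huang, Yin and Zhou [FHYZ]. An elliptic point is isolated, and the CR orbits around it are spheres. At the other points the orbits are not compact and may have holonomy, and the singular set may be a Cantor set. To our knowledge no smooth flattening theorem was known at such points; see also the survey [GS]. Our main result requires only a condition on the Levi form.

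\begin{theorem}\label{main}
Let $M\subset\C^{n+1}$, $n\ge2$, be a smooth submanifold of real codimension two that is non-minimal at its CR points, and let $p\in M$. Suppose that near $p$, $M$ lies in a smooth real hypersurface $\{r=0\}$, $dr\neq0$, whose Levi form at $p$ has at least two positive eigenvalues. Then there is a unique germ at $p$ of a smooth Levi-flat hypersurface $\wh M\subset\{r\le0\}$ with boundary $M$. It is transversal to $\{r=0\}$, and every smooth CR function on $M$ extends to a smooth CR function on $\wh M$ near $p$.
\end{theorem}

In the coordinates \eqref{graph}, the hypothesis says that the Hermitian part of $c\mathcal B$ has two positive eigenvalues for some $c\in\C$. Nothing is assumed about $\mathcal A$, about the other eigenvalues, or about the set of CR singular points. At CR points the theorem is a form of Lewy's extension theorem; compare Hill--Taiani [HT]. When $M\subset\C^n\times\R$ and the quadratic part of $F$ is non-degenerate, the statement on CR functions is due to Lebl, Noell and Ravisankar [LNR1].

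\begin{corollary}\label{cor}
Let $M\subset\C^{n+1}$, $n\ge2$, be a smooth submanifold of real codimension two, non-minimal at its CR points, and let $p$ be a non-degenerate CR singular point.
\begin{enumerate}
\item[(a)] If $n\ge3$, or if $n=2$ and $p$ is definite, then $M$ can be smoothly flattened at $p$.
\item[(b)] If $p$ is definite, then $\wh M$ is the local hull of holomorphy: for every small closed ball $B$ about $p$, the intersection of all pseudoconvex neighborhoods of $M\cap B$ coincides with $\wh M$ near $p$.
\item[(c)] If $\mathcal B$, made Hermitian, has two eigenvalues of each sign, then near $p$, $M$ lies in the interior of a smooth Levi-flat hypersurface.
\end{enumerate}
\end{corollary}

These statements are sharp in two respects. Example \ref{ex1} is a smooth non-minimal $M\subset\C^3$ with quadratic part $|z_1|^2-|z_2|^2$ that cannot be smoothly flattened, although every real analytic one can by [FH]. So two eigenvalues cannot be replaced by one. Example \ref{ex2} has a definite singular point but no first integral with the expected quadratic part. So the smooth problem cannot be reduced to submanifolds of $\C^n\times\R$.

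Since Theorem \ref{main} makes no genericity assumption, it can be applied at every step of a continuity argument. This gives a global theorem.

\begin{theorem}\label{global}
Let $D\subset\C^n\times\R$, $n\ge2$, be a bounded domain with smooth boundary such that $D\times i\R$ is strongly pseudoconvex. Let $g\in C^\infty(\p D)$ be real, and let $M=\{v=g(z,u)\}$ be its graph. Then $g$ extends to a function $G\in C^\infty(\ov D)$ with Levi-flat graph if and only if $M$ is non-minimal at its CR points. The extension is unique.
\end{theorem}

For strongly convex $D$ and $M$ with exactly two complex points, both elliptic, a Lipschitz solution that is smooth away from these points was obtained in [DTZ2]. Under the same assumption on the complex points, [FHYZ] proves smoothness up to the boundary in general strongly pseudoconvex domains. See [LNR2] for a real analytic result. Theorem \ref{global} is restricted to graphs, but it allows any set of complex points, any topology of $M$, and non-compact orbits.

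We now describe the proof and the organization of the paper. In \S2 we collect some consequences of non-minimality and of Levi-flatness. In \S3 we slice $M$ into elliptic surfaces, as in [Bur], [HY1] and [FH]. Their Bishop discs sweep out a smooth hypersurface, and the problem is to show that it is Levi-flat. For this, the boundary of each disc must lie in one CR orbit. At a hyperbolic point such a curve need not be contractible in its orbit, and a priori the orbit could spiral around it. The main new step, in \S4, rules this out by a Hartogs theorem for quadratic models combined with Kerner's theorem on envelopes of covering spaces. In \S5 a blow-up argument reduces every small disc to one of these models, whatever the singular set is. There we prove Theorem \ref{main} and Corollary \ref{cor} and give the examples. In \S6 we prove Theorem \ref{global}.

\section{Consequences of non-minimality and of Levi-flatness}

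Let $M=\{w=F(z)\}$ be a smooth graph, and use $z$ as a coordinate on $M$. Where $\db F\ne0$, $M$ is generic and $T^{1,0}M=\{X:X\bar F=0\}$. A smooth function $f$ is CR if $\bar Xf=0$ for all such $X$. In particular $F$ is CR. We call $F$ \emph{non-minimal} if $M$ is non-minimal wherever $\db F\ne0$.

The Levi form of $M$ is $\p\db F(X,\bar X)=-\db F([X,\bar X])$, for $X\in T^{1,0}M$. If a real function $r(z,w)$ vanishes on $M$, differentiating $r(z,F(z))=0$ gives
\begin{equation}\label{levi}
\p\db r(X,\bar X)=-2\Re\big(r_w\,\p\db F(X,\bar X)\big),\qquad X\in T^{1,0}M .
\end{equation}
Here $X$ is lifted to $\C^{n+1}$ on the left. The formula also holds, for every $X$, at points where $\db F=0$.

\begin{lemma}\label{orbits}
Let $F$ be non-minimal.
\begin{enumerate}
\item[(a)] Where $\db F\neq0$ and the Levi form is not zero, $T^cM$ and its brackets span a smooth integrable distribution $E$ of rank $2n-1$.
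\item[(b)] The restriction of $F$ to any plane $\{z_3,\dots,z_n\ \text{constant}\}$ is non-minimal.
\end{enumerate}
\end{lemma}

\begin{proof}
All iterated brackets of sections of $T^cM$ are tangent at $q$ to the submanifold $N$ through $q$. In (a), $T^cM$ and one bracket already span a space of dimension $2n-1$, which must therefore be $T_qN$. This proves (a). If $(F_{\bar z_1},F_{\bar z_2})\ne0$, then $T^cM$ is transversal to the plane in (b). So $N$ meets the plane in a submanifold of dimension at most three, which has the required property.
\end{proof}

We call the leaves of $E$ \emph{orbits}. They are real hypersurfaces of $\C^n$ whose complex tangent spaces are those of $M$. Conversely, suppose that $M$ bounds a smooth Levi-flat hypersurface $H$. At generic points of $M$, the distribution $T^cH\cap TM$ has rank $2n-1$, is integrable and contains $T^cM$. So $M$ is non-minimal there, and $T^cH\cap TM=E$ wherever $E$ is defined.

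\begin{lemma}\label{compare}
Let $H=\{v=h(z,u)\}$ be a smooth Levi-flat graph over a compact region, and let $r=v-h$ or $r=h-v$. There is a constant $K$ such that, for every $t$, the function
\[
\psi_t=-\log(t-r)+K(|z|^2+|w|^2)
\]
is plurisubharmonic where $r<t$. Consequently, a holomorphic disc that lies over the region and has its boundary in $H$ lies in $H$.
\end{lemma}

\begin{proof}
All level sets of $r$ are translates of $H$, so $|\p\db r(X,\bar X)|\le C|\p r(X)||X|$ for every $X$. Take $K=C^2$. Let $m\geq0$ be the maximum of $r$ on the disc. The maximum principle for $\psi_t$ gives $-\log(t-m)\le-\log t+C'$ for all $t>m$. Hence $m=0$.
\end{proof}

\begin{lemma}\label{glue}
Let $H^\pm$ be smooth Levi-flat hypersurfaces with the same boundary $M$. Suppose that they are transversal to a hypersurface containing $M$ and lie on opposite sides of it. Suppose also that the generic points of $M$ with non-zero Levi form are dense. Then $H^+\cup H^-$ is a smooth hypersurface.
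\end{lemma}

\begin{proof}
At a generic point with $\p\db F(X,\bar X)\ne0$, formula \eqref{levi} shows that $TH^\pm$ is spanned by $TM$ and the vector $(0,\p\db F(X,\bar X))$. By density, $H^+$ and $H^-$ are tangent along $M$. Locally they are thus graphs of two functions, over the two sides of a hypersurface, with the same Cauchy data.

Both functions satisfy the quasilinear second order equation which says that the trace of the Levi form vanishes. Its principal symbol is a non-zero multiple of $\sum_j|\xi(X_j)|^2$, where the $X_j$ form a frame of $T^{1,0}H^\pm$. So $M$ is non-characteristic at its generic points. All derivatives of the two functions therefore agree at these points, and by continuity along $M$.
\end{proof}

\section{Bishop discs in the slices}

Non-minimality plays no role in this section. Write $z=(\zeta,\tau)\in\C\times\C^{n-1}$, and assume that
\begin{equation}\label{slice}
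F(\zeta,0)=|\zeta|^2+O(|\zeta|^3).
\end{equation}
For small $\tau$, the surface $w=F(\zeta,\tau)$ has an elliptic complex tangent at $\zeta=c(\tau)$, where $c$ is the smooth solution of $F_{\bar\zeta}=0$. Part (a) below is a form of the regularity theorem of [KW2] and [Hu]; see also [Bur]. We include a proof because we need the parametrization.

\begin{proposition}\label{bishop}
Near the origin there are a smooth real function $\rho(z)$ and a smooth function $W(z,s)$ on $\{s\ge\rho(z)\}$ with the following properties.
\begin{enumerate}
\item[(a)] $W$ is holomorphic in $\zeta$, $W_s(0)=1$, and $W(z,\rho(z))=F(z)$. The function $\rho(\cdot,\tau)$ is strictly convex, with minimum $0$ at $c(\tau)$. Thus $\gamma_{\tau,s}=\{\rho(\cdot,\tau)=s\}$ is a simple closed curve for small $s>0$.
\item[(b)] If $F(\cdot,\tau)$ extends holomorphically to the interior of a smooth simple closed curve near $0$, then this curve is one of the $\gamma_{\tau,s}$.
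\item[(c)] If a smooth function $f(z)$ extends holomorphically to the interior of every $\gamma_{\tau,s}$, then the extension $\wt f(z,s)$ is smooth on $\{s\ge\rho\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Translate $\zeta$ by $c(\tau)$, subtract from $F$ a polynomial in $\zeta$, and divide by a function of $\tau$. These changes do not affect the assertions, so we may assume
\[
F=q_\tau(\zeta)+O(|\zeta|^3),\qquad q_\tau=|\zeta|^2+2\Re(\lambda(\tau)\zeta^2),\qquad\lambda(0)=0 .
\]

\emph{Formal solution.} Give $s$ weight two. Consider the polynomials $g(\zeta,s)$ of weight $k$ with $\Re g(0,s)=0$. They form a real vector space of dimension $k+1$. The map $g\mapsto\Im g(\zeta,q_\tau)$ is injective on it, because a holomorphic function that is real on the ellipse $q_\tau=1$ is constant. By counting dimensions, every homogeneous polynomial $e(\zeta,\bar\zeta)$ of degree $k$ has a unique decomposition
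\begin{equation}\label{fischer}
e=g(\zeta,q_\tau)+\sigma,\qquad\sigma\ \text{real},
\end{equation}
and it depends smoothly on $\tau$. By induction we obtain polynomials $W_N(\zeta,s)=s+\cdots$ and real polynomials $\rho_N=q_\tau+\cdots$, with coefficients smooth in $\tau$, such that
\[
\Re W_N(0,s)=s,\qquad W_N(\zeta,\rho_N)=F+O(|\zeta|^{N+1}).
\]

\emph{Exact solution.} The function $F_\eps(\zeta)=\eps^{-2}F(\eps\zeta,\tau)$ is smooth in $(\zeta,\eps,\tau)$, also at $\eps=0$. We seek functions $Z=\xi(1+a(\xi))$ and $V=1+b(\xi)$, holomorphic in the unit disc and of class $C^{1,\alpha}$ on its closure, such that
\begin{equation}\label{RH}
\Im a(0)=\Re b(0)=0,\qquad V=F_\eps(Z)\quad\text{on }|\xi|=1 .
\end{equation}
At $(\eps,\tau)=0$ the linearization is $(a,b)\mapsto b-2\Re a$, an isomorphism onto the complex valued $C^{1,\alpha}$ functions on the circle. The implicit function theorem gives a unique small solution for small $(\eps,\tau)$.

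The disc $(Z,V)$ is attached to a smooth totally real surface, so it is smooth up to the boundary [Ch]. The linearization at this disc is an invertible Riemann--Hilbert problem with smooth coefficients, so it is invertible in every $C^{k,\alpha}$. Applying the implicit function theorem in these spaces, we see that $Z$ and $V$ are smooth in $(\xi,\eps,\tau)$.

For $\eps>0$ the curves $\eps Z(\{|\xi|=1\})$ foliate a punctured neighborhood of $0$. Define $\rho=\eps^2$ on these curves and $W(\eps Z(\xi),\tau,\eps^2)=\eps^2V(\xi)$ for $|\xi|\le1$. It remains to prove smoothness at $\eps=0$.

\emph{Smoothness.} Let $Z_N$ be the normalized Riemann map onto the domain bounded by the curve $\eps^{-2}\rho_N(\eps\zeta)=1$, and put $V_N=\eps^{-2}W_N(\eps Z_N,\eps^2)$. These functions are smooth in $(\xi,\eps,\tau)$ for small $\eps$, and they solve \eqref{RH} up to an error $O(\eps^{N-1})$. Hence they differ from $Z$ and $V$ by $O(\eps^{N-1})$. It follows that, in the variables $(\xi,\eps,\tau)$, both $\rho-\rho_N$ and $W-W_N$ are $\eps^{N+1}$ times smooth functions.

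In these variables, the derivatives with respect to $\zeta,\bar\zeta,s,\tau,\bar\tau$ are $\eps^{-2}$ times smooth vector fields. So the derivatives of order at most $N/2$ of both differences tend to zero with $\eps$. Since $N$ is arbitrary, $\rho$ and $W$ are smooth, and (a) follows.

(b) Let $V$ be the extension, and let $s$ be the maximum of $\rho(\cdot,\tau)$ on the curve. Then $y=W(\cdot,\tau,s)-V$ is holomorphic inside the curve. On the curve, $y=\int_\rho^sW_s$, so $|\Im y|\le\Re y$. At a point of the curve where $\rho=s$, we get $y=0$, and the tangential derivatives of $\Re y$ and of $\Im y$ vanish. Hence the normal derivative of the non-negative harmonic function $\Re y$ vanishes there. By Hopf's lemma $\Re y\equiv0$, so $\rho\equiv s$ on the curve.

(c) Suppose that $f-f_{k-1}(\zeta,\rho)=O(|\zeta|^k)$, where $f_{k-1}(\zeta,s)$ is a polynomial with coefficients smooth in $\tau$. Let $e$ be the part of degree $k$ of this difference. Rescaling and letting $s\to0$, we see that $e$ extends holomorphically from the ellipse $q_\tau=1$. Then the real polynomial $\sigma$ in \eqref{fischer} is constant on the ellipse. So $e$ is a polynomial in $\zeta$ and $q_\tau$, and we obtain $f_k$. In the variables $(\xi,\eps,\tau)$, the difference $\wt f-f_N$ is the Poisson integral of $\eps^{N+1}$ times a smooth function. We conclude as in (a).
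\end{proof}

We put
\begin{equation}\label{hat}
\wh M=\{(z,W(z,s)):s\ge\rho(z)\}.
\end{equation}
Since $W_s(0)=1$, this is a smooth graph $v=h(z,u)$ over the region $\{u\ge\Re F(z)\}$, and its boundary is $M$. It is the union of $M$ and the \emph{Bishop discs}, on which $\tau$ and $s$ are constant.

\section{A Hartogs theorem with monodromy}

In this section $n=2$. A \emph{model} is a real quadratic polynomial $Q$ on $\C^2$ with $Q(z_1,0)=|z_1|^2-1$, such that either $Q$ is strictly plurisubharmonic or
\begin{equation}\label{heis}
Q=|z_1|^2-1+2\Re(az_2),\qquad a\ne0 .
\end{equation}
We allow $Q$ to have critical points on $\{Q=0\}$. Let $\gamma$ be the unit circle in the line $z_2=0$. Let $\Gamma$ be the component of $\{Q=0,\ dQ\ne0\}$ that contains $\gamma$. It is a strongly pseudoconvex hypersurface, in general neither compact nor simply connected. Our aim is the following statement.

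\begin{proposition}\label{key}
Let $F_k$ be non-minimal smooth functions, defined on domains that exhaust $\C^2$ and converging to a model $Q$ in $C^\infty$ on compact sets. For large $k$ there is a smooth simple closed curve $\gamma_k$ in the line $z_2=0$, passing through $(1,0)$ and converging to $\gamma$, with these properties. The curve $\gamma_k$ lies in an orbit of $F_k$, and every smooth CR function on the graph of $F_k$ extends holomorphically from $\gamma_k$ to its interior.
\end{proposition}

Choose a vector field $\nu$ along $\Gamma$ with $\nu Q>0$ and $\nu(z_1,0)=(z_1,0)$ on $\gamma$. Let $\delta$ be a positive continuous function on $\Gamma$, so small that the points $p-t\nu(p)$, $|t|\le\delta(p)$, form a tubular neighborhood. Put
\[
U=\{p-t\nu(p):p\in\Gamma,\ 0<t<\delta(p)\}.
\]
Fix $0<\eps<\min_\gamma\delta$, and let $\gamma'\subset U$ be the circle $|z_1|=1-\eps$, $z_2=0$.

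\subsection{Single-valued functions}

\begin{lemma}\label{moment}
For every $f$ holomorphic in $U$, $\int_{\gamma'}f\,dz_1=0$.
\end{lemma}

\begin{proof}
Write $Q(z_1,\tau)=|z_1-\alpha(\tau)|^2+\mu(\tau)$. Here $\alpha$ is real affine, $\mu$ is a real polynomial of degree at most two, and $\mu(0)=-1$. Let $T$ be the component of $\{\mu<0\}$ that contains $0$. For $\tau\in T$, let $\Delta_\tau$ be the closed disc $\{Q\le0,\ z_2=\tau\}$. Its boundary lies in $\Gamma$, and slightly smaller circles lie in $U$. The integral $I_f(\tau)$ of $f\,dz_1$ over such a circle is a holomorphic function on $T$. We must show that $I_f(0)=0$.

Suppose first that $\mu$ takes a positive value, as it does for \eqref{heis}. On the segment from $0$ to such a point, the first zero $\tau_0$ of $\mu$ is simple. So $(\alpha(\tau_0),\tau_0)\in\Gamma$. For $\tau\in T$ close to $\tau_0$, the whole interior of $\Delta_\tau$ lies in $U$. Hence $I_f$ vanishes on an open set, and therefore on $T$.

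Suppose now that $\mu\le0$. Then $Q=\Re P+h$, where $P$ is a holomorphic polynomial and $h$ is a positive definite Hermitian form. In particular $\Re P\le-h$ on $\{Q\le0\}$. The set
\[
Y=\{(\alpha(\tau),\tau):\mu(\tau)=0\}
\]
is empty, a point or a real line. It is disjoint from $\Delta_0$, and $Q$ and $dQ$ vanish on it.

We claim that some complex affine function $\ell$ vanishes on $Y$ and has no zero on $\Delta_0$. This is clear if $Y$ is empty or a point. If $Y$ is a real line, let $\{\ell=0\}$ be the complex line that contains it. On that line $Q$ is strictly subharmonic and vanishes to second order along $Y$. So $Q>0$ there off $Y$, which proves the claim.

Since $\ell(\Delta_0)$ is convex, we may assume that $\Re\ell>0$ on $\Delta_0$. For small $\beta>0$ and $\eta>0$, the function $\phi=\ell e^{\beta P}$ then satisfies $\Re\phi>2\eta$ on $\Delta_0$. Moreover, $\max_{\Delta_\tau}|\phi|\to0$ as $\tau$ leaves the compact subsets of $T$. At infinity this follows from $\Re P\le-h$. At $\p T$ it holds because the discs shrink to points of $Y$. Choose a domain $T'\Subset T$ containing $0$ such that $|\phi|<\eta$ on $\Delta_\tau$ for all $\tau\in\p T'$.

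By Runge's theorem there are polynomials $p_j$ in one variable that tend uniformly to $1$ on $\phi(\Delta_0)$, and to $0$ on the closed disc of radius $\eta$ about the origin. The circles over $\p T'$ can be taken in a fixed compact subset of $U$. The maximum principle now gives
\[
|I_f(0)|=\lim_j|I_{fp_j(\phi)}(0)|\le\limsup_j\max_{\p T'}|I_{fp_j(\phi)}|=0 .\qedhere
\]
\end{proof}

\subsection{Many-valued functions}

We write $\mathcal E(\Omega)$ for the envelope of holomorphy of a Riemann domain $\Omega$ over $\C^2$. We use the following standard facts [JP]. The envelope is Stein. Holomorphic maps from $\Omega$ to Stein manifolds extend to it. By Oka's theorem, a Riemann domain is Stein if minus the logarithm of its boundary distance is plurisubharmonic. We also need the following theorem of Kerner [Ke], whose use for many-valued functions is familiar from Nemirovski--Shafikov [NS].

\medskip
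\noindent{\bf Kerner's theorem.} \emph{If $\wt\Omega\to\Omega$ is the universal covering, then the induced map $\mathcal E(\wt\Omega)\to\mathcal E(\Omega)$ is the universal covering of $\mathcal E(\Omega)$.}
\medskip

An orbit of $F_k$ stays close to $\Gamma$ only for a bounded number of turns. So we need a version for a bounded part of the universal covering $\wt U$ of $U$. Fix a lift $\wt\gamma':[0,2\pi]\to\wt U$ of $\gamma'$.

\begin{lemma}\label{kerner}
There is a domain $V\Subset\wt U$ containing $\wt\gamma'$ with the following property. For each $f$ holomorphic in $V$ there is a function $f^*$, holomorphic near the disc $|z_1|\le1-\eps$, such that $f(\wt\gamma'(\theta))=f^*((1-\eps)e^{i\theta})$ for $0\le\theta\le2\pi$.
\end{lemma}

\begin{proof}
Embed $\mathcal E(U)$ as a closed submanifold of some $\C^m$. Apply Lemma \ref{moment} to the coordinate functions multiplied by powers of $z_1$. It shows that $\gamma'$ bounds a holomorphic disc in $\C^m$, which is holomorphic across its boundary. By the identity theorem the disc lies in $\mathcal E(U)$. By Kerner's theorem it lifts to a disc in $\mathcal E(\wt U)$ whose boundary is the image of $\wt\gamma'$.

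Exhaust $\wt U$ by domains $V_1\Subset V_2\Subset\cdots$ containing $\wt\gamma'$, and let $\mathcal X$ be the direct limit of the $\mathcal E(V_j)$. Two schlicht balls of $\mathcal E(V_j)$ over the same ball that meet in $\mathcal X$ already coincide at a finite stage. Hence $\mathcal X$ is Hausdorff, and it is a Riemann domain over $\C^2$.

A continuous map from a compact ball or disc to $\mathcal X$ lifts to some $\mathcal E(V_j)$. Indeed, it lifts on each of finitely many small convex pieces, and the lifts agree on the overlaps after $j$ is increased. In particular, the boundary distance of $\mathcal X$ is locally the increasing limit of the boundary distances of the $\mathcal E(V_j)$. By Oka's theorem $\mathcal X$ is Stein, so the natural map $\wt U\to\mathcal X$ extends to $\mathcal E(\wt U)$.

We thus get a holomorphic disc in $\mathcal X$ bounded by the image of $\wt\gamma'$. It lifts to $\mathcal E(V_j)$ for some $j$. After increasing $j$, the boundary of the lift is the image of $\wt\gamma'$. Take $V=V_j$, and let $f^*$ be the restriction to this disc of the extension of $f$ to $\mathcal E(V_j)$.
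\end{proof}

\subsection{Proof of Proposition \ref{key}}

We first choose $\delta$. Near a point of $\Gamma$ there are holomorphic coordinates in which $\Gamma$ is strongly convex. Every smooth hypersurface that is $C^2$-close to $\Gamma$ is then also convex. By Lewy's theorem [Bog], a smooth CR function on such a hypersurface extends holomorphically to a cap of fixed size, smoothly up to the hypersurface. By the maximum principle, the $C^1$ norm of the extension is bounded by a fixed multiple of that of the function.

Cover $\Gamma$ by a locally finite family of balls whose pseudoconvex sides lie in such caps. Take $\delta$ so small that each segment $\{p-t\nu(p):|t|\le\delta(p)\}$ lies in one of the balls. This fixes $U$. We then fix $\eps$, and the domain $V$ of Lemma \ref{kerner}.

Let $\pi:\wt\Gamma\to\Gamma$ be the universal covering. We use $(p,t)\mapsto\pi(p)-t\nu(\pi(p))$ as coordinates, so that $\wt U=\{(p,t):p\in\wt\Gamma,\ 0<t<\delta(\pi(p))\}$. Let $\wt\gamma:\R\to\wt\Gamma$ be the lift of $\gamma$ that corresponds to $\wt\gamma'$. Choose domains $K'\Subset K\Subset\wt\Gamma$ such that $K'$ contains $\wt\gamma([0,2\pi])$ and the projection of $\ov V$.

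The Levi form of $\Gamma$ is not zero. So near any compact part of $\Gamma$, the distribution $E_k$ of Lemma \ref{orbits} is defined for large $k$, and it converges to $\ker dQ$ in $C^\infty$. Consider the leaf of $E_k$ through $(1,0)$. For large $k$, any given path in $\wt\Gamma$ from $\wt\gamma(0)$ lifts to this leaf, and so does any given homotopy of such paths. Since $\wt\Gamma$ is simply connected and $\ov K$ is compact, for large $k$ the leaf contains an immersed graph
\[
t=h_k(p),\quad p\in K,\qquad h_k(\wt\gamma(0))=0,\qquad h_k\to0\ \text{in }C^\infty .
\]

Let $f$ be a smooth CR function on the graph of $F_k$. Its restriction to the leaf is CR. Two local Lewy extensions of this restriction agree near the leaf, and hence along each of the segments above. So they patch to a holomorphic function $\wh f$ on
\[
\{(p,t):p\in K',\ h_k(p)<t<\delta(\pi(p))\},
\]
which is smooth up to the leaf. For large $k$ this set contains $V$, and Lemma \ref{kerner} applies to $\wh f$.

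Take first $f=F_k$. Since $Q=0$ on $\Gamma$, the restriction of $F_k$ to the leaf tends to zero in $C^1$. Therefore $\wh F_k\to0$ in $C^1$. Over $\wt\gamma$, the leaf meets the line $z_2=0$ in the curve
\[
z_1=R_k(\theta)e^{i\theta},\qquad R_k(\theta)=1-h_k(\wt\gamma(\theta)).
\]
By Lemma \ref{kerner}, the branches of $\wh F_k$ at $\theta=0$ and at $\theta=2\pi$ agree near $z_1=1-\eps$. Hence they agree on the real segment from $1-\eps$ to the smaller of $R_k(0)$ and $R_k(2\pi)$.

Use the branch that belongs to the larger of these two numbers. Then $F_k-\wh F_k$ vanishes at both $z_1=R_k(0)$ and $z_1=R_k(2\pi)$. But on the real axis $\Re(F_k-\wh F_k)$ is $C^1$-close to $z_1^2-1$, so it is strictly increasing near $1$. Thus $R_k(2\pi)=R_k(0)$.

The curve is an integral curve of a smooth line field, so it closes up to a smooth simple closed curve $\gamma_k$. For any CR function $f$, the functions $\wh f$ and $(\wh f)^*$ together extend $f$ to the interior of $\gamma_k$. \qed

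\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}

\subsection{Choice of coordinates}

Let $p=0$. We claim that $M$ can be written as a graph $w=F(z)$ satisfying \eqref{slice}, with $r_u(0)<0$, in such a way that one of the following holds:
\begin{enumerate}
\item[(i)] $F_{\bar z_2}(0)\ne0$;
\item[(ii)] $dF(0)=0$, and the quadratic part of $F(z_1,z_2,0)$ is real and strictly plurisubharmonic.
\end{enumerate}
Let $\Pi$ be a complex $2$-plane, tangent to $\{r=0\}$ at $0$, on which the Levi form of $r$ is positive.

If $M$ is generic at $0$, then $T^c_0M$ meets $\Pi$ in at least a line. Choose linear coordinates in which $T_0M=\{w=\bar z_2\}$ and this line is the $z_1$-axis. The changes $z_2\mapsto z_2+az_1^2$ and $w\mapsto w+a'z_1^2$ remove the terms $\bar z_1^2$ and $z_1^2$ from $F$. By \eqref{levi} the coefficient of $|z_1|^2$ is not zero. Dividing $w$ by it, we get \eqref{slice} and (i).

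Otherwise we may assume that $dF(0)=0$ and that $\Pi$ is the $(z_1,z_2)$-plane. The antiholomorphic part of the quadratic terms of $F$ vanishes on some line in $\Pi$, which we take as the $z_1$-axis. As before, we normalize the coefficient of $|z_1|^2$ to be $1$. By \eqref{levi}, a multiple of $\mathcal B|_\Pi$ has positive definite Hermitian part, so $\mathcal B|_\Pi$ is invertible. By Lemma \ref{orbits}(b) and [FH, Theorem 1.2], $\mathcal B|_\Pi$ is a multiple of a Hermitian matrix. With our normalization it is then Hermitian and positive definite. Adding a holomorphic quadratic form to $w$ gives \eqref{slice} and (ii).

In both cases, \eqref{levi} with $X=\p/\p z_1$ gives $r_u(0)<0$. This proves the claim.

Let $\wh M$ be given by \eqref{hat}. It is transversal to $\{r=0\}$ and lies in $\{r\le0\}$. At a point near $0$ with $\zeta\ne c(\tau)$ we have $F_{\bar z_1}\ne0$, and the Levi form of $M$ is not zero on the vector
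\[
\ov{F_{\bar z_2}}\,\frac{\p}{\p z_1}-\ov{F_{\bar z_1}}\,\frac{\p}{\p z_2}.
\]
In case (i) this is because the vector is nearly parallel to $\p/\p z_1$. In case (ii) it is because $\Re\p\db F>0$ on $\Pi$. So $E$ is defined along all the curves $\gamma_{\tau,s}$.

\subsection{The discs are attached to orbits}

\begin{lemma}\label{attached}
Let $f$ be a smooth CR function on $M$ near $0$. For all small $\tau$ and $s>0$, the curve $\gamma_{\tau,s}$ lies in an orbit, and $f$ extends holomorphically to its interior.
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence $(\tau_k,s_k)\to0$. Let $c_k=(c(\tau_k),\tau_k)$, and choose $\eps_k>0$ with $c(\tau_k)+\eps_k\in\gamma_{\tau_k,s_k}$. Then $\eps_k\to0$. Put
\[
b_k=F_{\bar z_2}(c_k),\qquad m_k=\max(\eps_k,|b_k|),\qquad t_k=\eps_k/m_k .
\]
After passing to a subsequence, $t_k\to t$ and $b_k/m_k\to b$, with $\max(t,|b|)=1$. For $x\in\C^2$ define
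\[
F_k(x)=\eps_k^{-2}F\big(c_k+(\eps_kx_1,\eps_kt_kx_2,0)\big)-\Lambda_k(x).
\]
Since $F_{\bar z_1}(c_k)=0$, the complex affine function $\Lambda_k$ can be chosen so that the $1$-jet of $F_k$ at $0$ is $-1+2\Re(\bar b_kx_2/m_k)$. By Lemma \ref{orbits}(b), $F_k$ is non-minimal. Let $F^{(2)}$ be the quadratic part of $F(z_1,z_2,0)$ at the origin. Then $F_k$ converges, in $C^\infty$ on compact sets, to
\[
Q(x)=F^{(2)}(x_1,tx_2)+2\Re(\bar bx_2)-1 .
\]
If $t=0$, then $Q$ has the form \eqref{heis}. If $t>0$, then $b_k\to0$, so we are in case (ii) and $Q$ is real and strictly plurisubharmonic. In either case $Q$ is a model.

Apply Proposition \ref{key} and scale back. For large $k$ we obtain a small closed curve in the line $\tau=\tau_k$ that passes through $c(\tau_k)+\eps_k$. It is tangent to $E$, and both $F$ and $f$ extend holomorphically to its interior. By Proposition \ref{bishop}(b) this curve is $\gamma_{\tau_k,s_k}$, a contradiction.
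\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{main}]
The map $(\zeta,\tau)\mapsto(\tau,\rho(\zeta,\tau))$ is a submersion from $\{\zeta\ne c(\tau)\}$ onto $\{s>0\}$. Its fibers are the connected curves $\gamma_{\tau,s}$, which are tangent to $E$ by Lemma \ref{attached}. So $E$ descends to a codimension one foliation of $\{s>0\}$. Its leaves are locally graphs $s=\sigma(\tau)$, because $T^cM$ projects onto the $\tau$-space where $F_{\bar\zeta}\ne0$.

Fix such a graph, and let $f$ be a smooth CR function on $M$. By Lemma \ref{attached} and Proposition \ref{bishop}(c), $f$ has a smooth extension $\wt f(z,s)$. The function
\[
y(\zeta,\tau)=\wt f(\zeta,\tau,\sigma(\tau))
\]
is holomorphic in $\zeta$, and it equals $f$ on the orbit $\{\rho=\sigma(\tau)\}$. The vector fields $\p_{\bar\tau_j}-(F_{\bar\tau_j}/F_{\bar\zeta})\p_{\bar\zeta}$ are tangent to the orbit and annihilate $f$. Hence $\p y/\p\bar\tau_j=0$ on the orbit. This derivative is holomorphic in $\zeta$, so it vanishes identically. Thus $y$ is holomorphic.

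For $f=F$ we have $\wt f=W$. So the complex hypersurfaces $w=W(\zeta,\tau,\sigma(\tau))$ fill the interior of $\wh M$, and $\wh M$ is Levi-flat. For general $f$, the function $\wt f$ is holomorphic on these leaves. It is the required CR extension.

Finally, let $H\subset\{r\le0\}$ be another smooth Levi-flat hypersurface with boundary $M$. Apply \eqref{levi} at $0$ to a defining function of $H$, with $X=\p/\p z_1$. It shows that $T_0H=T_0M\oplus\R\,\p/\p u$. Since $r_u(0)<0$, $H$ is a graph over $\{u\ge\Re F\}$. By Lemma \ref{compare} it contains all small Bishop discs. So $H=\wh M$ near $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By [FH, Theorem 1.2] we may take $\mathcal B$ to be Hermitian. In (a) and (b), we may also assume that it has two positive eigenvalues, after changing the sign of $w$. The Levi form of $r=\Re F-u$ at $0$ is $\mathcal B$, so Theorem \ref{main} gives (a). For (c), apply the theorem to both $r$ and $-r$, and use Lemma \ref{glue}.

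In (b), $\Re F$ is plurisubharmonic near $0$, and $\wh M=\{v=h(z,u),\ u\ge\Re F\}$. Let $B_\eps$ be the open $\eps$-neighborhood of $B$, and let $C>\sup|h_u|$. The open sets
\[
\{(z,w)\in B_\eps:\ u+\eps>\Re F(z),\ |v-h(z,u+\eps)|<C\eps\}
\]
are cut out of pseudoconvex sets by translates of $\wh M$, so they are pseudoconvex. Their intersection is $\wh M\cap B$. Conversely, the Bishop discs shrink to points of $M$. By the continuity principle, those near $0$ lie in every pseudoconvex neighborhood of $M\cap B$.
\end{proof}

\subsection{Examples}

\begin{example}\label{ex1}
Let $q=|z_1|^2-|z_2|^2$. Following an example in [LNR1], put
\[
\phi=e^{-1/q^2}/z_1\ \ (q>0),\qquad\phi=0\ \ (q=0),\qquad\phi=e^{-1/q^2}/z_2\ \ (q<0).
\]
This function is smooth, because $|z_1|^2\ge q$ and $|z_2|^2\ge-q$. Let $M\subset\C^3$ be the graph of $F=q+\phi$. Near $0$, $\db F$ is a non-vanishing multiple of $\db q$. So $0$ is an isolated non-degenerate CR singular point, and the level sets of $q$ show that $M$ is non-minimal at its CR points.

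Suppose that $M$ bounds a smooth Levi-flat hypersurface $H$ near $0$. By \eqref{levi}, $H$ is tangent to $v=0$. So it is a graph over $\{u\ge\Re F\}$ or over $\{u\le\Re F\}$. The second case is treated like the first after exchanging $z_1$ and $z_2$ and changing the sign of $w$.

In the first case, $H$ contains the small Bishop discs of the slice $z_2=0$, by Lemma \ref{compare}. Their boundaries are then tangent to $T^cH\cap TM=E=\ker dq$, so they are circles $|z_1|^2=s$. But on such a circle $F=s+e^{-1/s^2}/z_1$, which has no holomorphic extension. Hence $M$ cannot be smoothly flattened. The product $M\times\C^{n-2}$ gives an example for every $n$.
\end{example}

\begin{example}\label{ex2}
Let $q=|z_1|^2+|z_2|^2+4\Re(z_1z_2)$. Near $0$ we have $|z_1|\ge|u|$ wherever $q\le u<0$. Define a graph $v=h(z,u)$ over $\{u\ge q\}$ as follows. For $u\ge0$ put $h=0$. For $u<0$ take the solution of
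\[
\Im e^{-1/w}=\log|z_1|
\]
that is closest to $v=0$. Substituting $v=u^2y$ and using the implicit function theorem, we find $h=u^2\Phi(u,e^{1/u}\log|z_1|)$, where $\Phi$ is real analytic and $\Phi(u,0)=0$. So $h$ is smooth and vanishes to infinite order on $u=0$. Its graph is Levi-flat. The boundary $M$ of the graph is therefore non-minimal, and it has a definite singular point with quadratic part $q$.

Where $u<0$, the many-valued function $\Re e^{-1/w}+\arg z_1$ is constant along the orbits. On the surface $z_2=-\bar z_1$ in $M$ we have $q=-2|z_1|^2$. There $\Re e^{-1/w}$ depends only on $|z_1|$, and it tends to infinity as $z_1\to0$. So the orbits meet this surface in spirals that converge to $0$. Every continuous function that is constant on the orbits is thus constant on the surface. In particular, $M$ carries no real smooth CR function of the form $q+o(|z|^2)$.
\end{example}

\section{Proof of Theorem \ref{global}}

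The necessity of non-minimality was noted in \S2. We now assume that $M$ is non-minimal at its CR points. A \emph{solution} on a relatively open subset of $\ov D$ containing $\p D$ is a smooth function with Levi-flat graph that equals $g$ on $\p D$.

We apply Theorem \ref{main} at each point of $M$, with the cylinder $\p D\times i\R$ as the hypersurface. Each germ $\wh M$ is transversal to the cylinder, and its boundary is a graph over $\p D$. So the germ is a graph over $\ov D$. By uniqueness the germs patch to a solution near $\p D$.

\subsection{A priori estimates}

Let $\varphi(z,u)$ be smooth near $\ov D$ and strictly plurisubharmonic as a function of $(z,w)$. For $c<\min_{\p D}\varphi$, put $D_c=\{x\in\ov D:\varphi(x)>c\}$. Let $G$ be a solution on $D_c$, and let $H$ be its graph. Maximum principles on the leaves go back to [BG]. Since $n\ge2$, we have one that needs no information on the inner boundary.

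\begin{lemma}\label{MP}
If $\psi$ is continuous on $H$ and plurisubharmonic on its leaves, then $\psi\le\max_M\psi$.
\end{lemma}

\begin{proof}
Let $c<c'<\min_{\p D}\varphi$ and $\eps>0$. Suppose that $\psi+\eps\varphi$ attains its maximum over $H\cap\{\varphi\ge c'\}$ at a point $x\notin M$. Consider the Levi polynomial at $x$ of the restriction of $\varphi$ to the leaf. Since $n\ge2$, its zero set contains a holomorphic curve through $x$. On this curve $\varphi\ge\varphi(x)$ near $x$. So $\psi+\eps\varphi$ has a local maximum on the curve, which contradicts strict plurisubharmonicity. Now let $\eps\to0$ and $c'\to c$.
\end{proof}

\begin{lemma}\label{apriori}
$G$ and all its derivatives are bounded on $D_c$.
\end{lemma}

\begin{proof}
Applying Lemma \ref{MP} to $\pm v$ bounds $G$. Locally, the interior of $H$ is given by $w=W(z,s)$, where $s$ is real, $W$ is holomorphic in $z$, and $\Re W_s>0$. In the coordinates $(z,s)$ put
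\[
a_j=W_{z_j},\qquad\vartheta=\arg W_s,\qquad X_j=\p/\p z_j,\qquad S=|W_s|^{-1}\p/\p s .
\]
In the coordinates $(z,u)$ these are
\begin{equation}\label{fields}
a_j=\frac{-2G_{z_j}}{G_u+i},\qquad\vartheta=\arctan G_u,\qquad X_j=\frac{\p}{\p z_j}+\frac{a_j}2\frac{\p}{\p u},\qquad S=\cos\vartheta\,\frac{\p}{\p u}.
\end{equation}
So they are globally defined and smooth up to $M$. The function $\vartheta$ is pluriharmonic on the leaves. By Lemma \ref{MP}, $|\vartheta|\le\max_M|\vartheta|<\pi/2$.

By the same lemma, every CR function that is smooth on $H$ up to $M$ is bounded. The $a_j$ are such functions. If $f$ is one, so are $X_jf$ and $e^{-i\vartheta}Sf=f_s/W_s$. With $b_j=e^{-i\vartheta}Sa_j=X_j\log W_s$, we have
\begin{equation}\label{comm}
X_j\vartheta=\frac{b_j}{2i},\qquad[X_j,S]=-\frac{b_j}2S .
\end{equation}

Let $\mathcal R_0$ be the algebra generated by $e^{\pm i\vartheta}$, by these CR functions and by their conjugates. Put $\kappa_k=S^k\vartheta$ and $\mathcal R_k=\mathcal R_0[\kappa_1,\dots,\kappa_k]$. Then $S\mathcal R_k\subset\mathcal R_{k+1}$. By \eqref{comm} and induction,
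\begin{equation}\label{kappa}
X_j\kappa_k+\tfrac k2\,b_j\kappa_k\in\mathcal R_{k-1}\qquad(k\ge1).
\end{equation}
Since $\kappa_k$ is real, each $\mathcal R_k$ is stable under $X_j$ and $\bar X_j$.

The elements of $\mathcal R_0$ are bounded. Suppose that those of $\mathcal R_{k-1}$ are bounded. By \eqref{kappa}, the functions $X_j\kappa_k$ and $\bar X_lX_j\kappa_k$ are $O(1+|\kappa_k|)$. So $\log(1+\kappa_k^2)$ has bounded complex Hessian along the leaves. For a large constant $A$, the function $\log(1+\kappa_k^2)+A\varphi$ is then plurisubharmonic on the leaves. By Lemma \ref{MP}, $\kappa_k$ is bounded.

Thus the algebra generated by $1/\cos\vartheta$ and all the $\mathcal R_k$ consists of bounded functions. By \eqref{fields}, it contains the first derivatives of $G$ and is stable under the derivatives in $z$, $\bar z$ and $u$.
\end{proof}

\subsection{Regular and critical levels}

\begin{lemma}\label{regular}
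Let $G$ be a solution on $D_c$.
\begin{enumerate}
\item[(a)] Near each point of $\{\varphi=c\}$ where $d\varphi\ne0$, $G$ extends uniquely to a smooth function with Levi-flat graph.
\item[(b)] If $c'<c$ and $\varphi$ has no critical value in $(c',c]$, then $G$ extends to a solution on $D_{c'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma \ref{apriori}, $G$ is smooth up to $\{\varphi=c\}$ near the point. Its graph over this level is a smooth submanifold of codimension two. That submanifold bounds $H$, so it is non-minimal, and it lies in the strongly pseudoconvex hypersurface $\{\varphi=c\}\times i\R$. By Theorem \ref{main} it bounds a unique smooth Levi-flat graph over $\{\varphi\le c\}$. Its generic points are dense, and its Levi form is not zero there by \eqref{levi}. So the two graphs fit together smoothly by Lemma \ref{glue}.

(b) By Zorn's lemma there is a maximal extension to a set $D_{c''}$ with $c'\le c''\le c$. If $c''>c'$, the local extensions given by (a) patch along the compact level $\{\varphi=c''\}$. This contradicts maximality.
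\end{proof}

\begin{lemma}\label{critical}
Suppose that the level $\{\varphi=c\}$ contains exactly one critical point $p$, and that $p$ is non-degenerate. Then every solution $G$ on $D_c$ extends to a neighborhood of $p$ with Levi-flat graph.
\end{lemma}

\begin{proof}
We move the critical point. Let $\mathcal H$ be the real Hessian of $\varphi$ at $p$, choose a vector $e$ with $\mathcal H(e,e)>0$, and put
\[
\varphi^*(x)=\varphi(x)+\eps\,\mathcal H(e,x-p).
\]
Fix a small $\eta>0$, and take $0<\eps\ll\eta$. Then $\varphi^*$ has one critical point near $p$, with critical value
\[
c^*=c-\tfrac12\eps^2\mathcal H(e,e)+O(\eps^3)\in(c-\eta,c).
\]
It has no critical value in $(c^*,c+\eta]$, and $\{\varphi^*>c+\eta\}\subset D_c$. By Lemma \ref{regular}(b), the restriction of $G$ to $\{\varphi^*>c+\eta\}$ extends to a solution $G^*$ on $\{\varphi^*>c^*\}$. This set contains $p$. It remains to show that $G^*(x)=G(x)$ for all $x\in D_c$ near $p$.

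Consider the leaf of the graph of $G$ over $x$, with $z$ as its coordinate. There $\varphi$ is uniformly strictly plurisubharmonic. So for some $\delta>0$ independent of $x$, the real Hessian of $\varphi$ on the leaf is at least $\delta$ on a real subspace of dimension $n\ge2$. This subspace contains a unit vector along which the first derivatives of both $\varphi$ and $\varphi^*$ are non-negative. Follow the leaf over the ray in that direction.

By Lemma \ref{apriori}, the derivatives of $\varphi$ and $\varphi^*$ along such paths are uniformly bounded, and those of $\varphi^*-\varphi$ are $O(\eps)$. Hence there is $t_0>0$, independent of $x$, $\eta$ and small $\eps$, such that both functions have second derivative at least $\delta/2$ along the path for $0\le t\le t_0$. So both increase by at least $\delta t^2/4$, and the path stays over the domains of $G$ and $G^*$. If $\eta<\delta t_0^2/8$, it ends over $\{\varphi^*>c+\eta\}$, where $G=G^*$.

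Near the endpoint, our leaf is therefore a leaf of the graph of $G^*$. By the identity theorem for complex hypersurfaces, this remains true along the whole path. Thus $G(x)=G^*(x)$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{global}]
The domain $D$ has a strictly plurisubharmonic defining function $\varphi(z,u)$. To get one, take such a function near $\p D$ and form its regularized maximum with $\eps(|z|^2+u^2)-\eta$, for suitable $0<\eps\ll\eta\ll1$. After a small perturbation, $\varphi$ is a Morse function with distinct critical values.

We have a solution on $D_c$ for $c<0$ close to $0$. Lemma \ref{regular}(b) extends it down to the next critical level. Lemmas \ref{critical} and \ref{regular}(a) extend it across that level, and the local extensions patch by the uniqueness in Lemma \ref{regular}(a). After finitely many steps we obtain a solution $G$ on $\ov D$.

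Let $G'$ be another solution, and let $m=\max(G'-G)\ge0$. Take the function $\psi_t$ of Lemma \ref{compare} for $r=v-G$ and $t>m$. Lemma \ref{MP}, applied on the graph of $G'$ with $c<\min\varphi$, gives $-\log(t-m)\le-\log t+C$. Hence $m=0$. By symmetry, $G'=G$.
\end{proof}

\bigskip
\centerline{\bf REFERENCES}
\medskip
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

[BG] E. Bedford and B. Gaveau, Envelopes of holomorphy of certain 2-spheres in $\C^2$, \emph{Amer. J. Math.} 105, 975--1009, 1983.

[BK] E. Bedford and W. Klingenberg, On the envelope of holomorphy of a 2-sphere in $\C^2$, \emph{J. Amer. Math. Soc.} 4, 1991.

[Bis] E. Bishop, Differentiable manifolds in complex Euclidean space, \emph{Duke Math. J.} 32, 1--21, 1965.

[Bog] A. Boggess, \emph{CR Manifolds and the Tangential Cauchy--Riemann Complex}, CRC Press, 1991.

[Bur] V. Burcea, On a family of analytic discs attached to a real submanifold $M\subset\C^{N+1}$, \emph{Methods Appl. Anal.} 20, 69--78, 2013.

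[Ch] E. M. Chirka, Regularity of the boundaries of analytic sets, \emph{Math. USSR-Sb.} 45, 291--335, 1983.

[CS] E. M. Chirka and N. V. Shcherbina, Pseudoconvexity of rigid domains and foliations of hulls of graphs, \emph{Ann. Scuola Norm. Sup. Pisa} 22, 707--735, 1995.

[DTZ1] P. Dolbeault, G. Tomassini and D. Zaitsev, On Levi-flat hypersurfaces with prescribed boundary, \emph{Pure Appl. Math. Q.} 6, 725--753, 2010.

[DTZ2] P. Dolbeault, G. Tomassini and D. Zaitsev, Boundary problem for Levi flat graphs, \emph{Indiana Univ. Math. J.} 60, 161--170, 2011.

[FH] H. Fang and X. Huang, Flattening a non-degenerate CR singular point of real codimension two, \emph{Geom. Funct. Anal.} 28, 289--333, 2018; arXiv:1703.09135.

[FHYZ] H. Fang, X. Huang, W. Yin and Z. Zhou, Bounding smooth Levi-flat hypersurfaces in a Stein manifold, arXiv:2409.08470.

[GS] X. Gong and L. Stolovitch, A survey on normal forms of real submanifolds with CR singularity, arXiv:2605.13157.

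[HT] C. D. Hill and G. Taiani, Families of analytic discs in $\C^n$ with boundaries on a prescribed CR submanifold, \emph{Ann. Scuola Norm. Sup. Pisa} 5, 327--380, 1978.

[Hu] X. Huang, On an $n$-manifold in $\C^n$ near an elliptic complex tangent, \emph{J. Amer. Math. Soc.} 11, 669--692, 1998.

[HK] X. Huang and S. Krantz, On a problem of Moser, \emph{Duke Math. J.} 78, 213--228, 1995.

[HY1] X. Huang and W. Yin, Flattening of CR singular points and analyticity of the local hull of holomorphy I, \emph{Math. Ann.} 365, 381--399, 2016.

[HY2] X. Huang and W. Yin, Flattening of CR singular points and analyticity of the local hull of holomorphy II, \emph{Adv. Math.} 308, 1009--1073, 2017.

[JP] M. Jarnicki and P. Pflug, \emph{Extension of Holomorphic Functions}, de Gruyter, 2000.

[KW1] C. Kenig and S. Webster, The local hull of holomorphy of a surface in the space of two complex variables, \emph{Invent. Math.} 67, 1--21, 1982.

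[KW2] C. Kenig and S. Webster, On the hull of holomorphy of an $n$-manifold in $\C^n$, \emph{Ann. Scuola Norm. Sup. Pisa} 11, 261--280, 1984.

[Ke] H. Kerner, \"Uberlagerungen und Holomorphieh\"ullen, \emph{Math. Ann.} 144, 126--134, 1961.

[LNR1] J. Lebl, A. Noell and S. Ravisankar, On Lewy extension for smooth hypersurfaces in $\C^n\times\R$, \emph{Trans. Amer. Math. Soc.} 371, 6581--6603, 2019.

[LNR2] J. Lebl, A. Noell and S. Ravisankar, On the Levi-flat Plateau problem, arXiv:1809.01276.

[MW] J. Moser and S. Webster, Normal forms for real surfaces in $\C^2$ near complex tangents and hyperbolic surface transformations, \emph{Acta Math.} 150, 255--296, 1983.

[NS] S. Nemirovski and R. Shafikov, Uniformization of strictly pseudoconvex domains I, \emph{Izv. Math.} 69, 1189--1202, 2005.

[Sh] N. V. Shcherbina, On the polynomial hull of a graph, \emph{Indiana Univ. Math. J.} 42, 477--503, 1993.
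\par}

\end{document}
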